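# Painlevé universality at the leading edge of rarefaction waves for non-integrable KdV equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $u_t+f(u)_x+u_{xxx}=0$ with step-like data of rarefaction type and a general flux $f$. We prove that the leading edge of the rarefaction wave is described by one universal profile, built from the Hastings–McLeod solution of Painlevé II. This holds for all sufficiently weak steps, and for an open set of steps of arbitrary strength. We also prove that the rarefaction wave is asymptotically stable inside the fan under arbitrarily large perturbations. The proofs use a new entropy identity in place of inverse scattering.

## 1. Introduction

Consider
$$u_t+f(u)_x+u_{xxx}=0,\qquad u(x,0)=u_0(x)\to u_\pm\quad(x\to\pm\infty).\tag{1.1}$$
Here $f$ is smooth, $f''\ne0$ on the closed interval between $u_-$ and $u_+$, and $f'(u_-)<f'(u_+)$. The rarefaction wave $u^R(x,t)$ equals $(f')^{-1}(x/t)$ in the fan $f'(u_-)\le x/t\le f'(u_+)$, and equals $u_\pm$ outside it. Does $u$ approach $u^R$, and how does dispersion resolve the corners of $u^R$? These questions go back to Gurevich and Pitaevskii [1].

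**Previous results.** For KdV, formal answers are given in [1, 2]. Andreiev, Egorova, Lange and Teschl [3] proved asymptotics for KdV away from the two edges. Fan, Wang and Zhang [4] derived Painlevé XXXIV formulas at the edges for defocusing mKdV, and [5] treats the Hirota equation. The papers [3–5] use Riemann–Hilbert problems and need exact integrability. For general $f$, the stability results I know of require viscosity; see for example [6].

Painlevé behaviour is widely expected to survive the loss of integrability; compare Dubrovin's conjecture on gradient catastrophe [7]. Following the perturbation theory of Deift and Zhou [8], it has been proved for short-range perturbations of mKdV with small decaying data, by Harrop-Griffiths [9] and by Chen, Liu and Tian [10]. The quadratic case $f''(u_+)\neq0$ is not perturbative for long times. For small localized KdV data, Ifrim, Koch and Tataru [11] prove linear-type decay up to the quartic time scale and explain why it ends there.

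**Results.** A *step from $u_-$ to $u_+$* is a smooth $u_0$ with $u_0-u_\pm\in L^2(\mathbb R_\pm)$ and $u_0'\in H^\infty$. It is *admissible* if also $x^n(u_0-u_+)\in L^2(\mathbb R_+)$ for all $n$. Write $x_\pm=\max(\pm x,0)$ and $\|v\|_X=\|\langle x_+\rangle^2v\|_2$.

Let $q$ be the Hastings–McLeod solution of $q''=yq+2q^3$, and put
$$U=q^2-q'.$$
A global solution has **property (P)** if there is $\gamma>0$ such that, for every $L$,
$$u(x,t)=u_+-\frac{6}{f''(u_+)}\,\frac{U(y)+O_L(t^{-\gamma})}{(3t)^{2/3}},\qquad y=\frac{x-f'(u_+)t}{(3t)^{1/3}},\tag{P}$$
as $t\to\infty$, uniformly for $y\ge-L$.

For $V\in a1_{x<0}+X$ with $a>0$, let $\psi$ solve $\psi''=V\psi$ with $\psi(+\infty)=1$. Call $V$ *subcritical* if $\psi>0$ on $\mathbb R$ and $-\psi'/\psi\to\sqrt a$ at $-\infty$. This is the usual condition of no negative eigenvalue and no zero resonance. It holds whenever $V\ge0$.

**Theorem A (universality).** *The solution of (1.1) is global and has property (P) in each of the following cases.*

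*(a) Weak steps. The flux is any smooth $f$ with $f''(u_+)\ne0$, and $u_0=u_++(u_--u_+)\varphi$. Here $\varphi$ is any admissible step from $1$ to $0$, and $0<f''(u_+)(u_+-u_-)<\varepsilon_0(f,u_+,\varphi)$.*

*(b) Steps of arbitrary strength. The flux and $u_\pm$ are as in (1.1), $T$ is sufficiently large, and $u_0$ is admissible with $\|u_0-u^R(\cdot,T)\|_X\le\eta$ and $\|u_0'-u^R_x(\cdot,T)\|_2\le1$. Here $\eta=\eta(f,u_\pm,T)>0$.*

*(c) Large data for KdV and mKdV. The datum $u_0$ is admissible, and either*

- *$f$ is quadratic and $-f''(u_0-u_+)/6$ is subcritical, or*
- *$f=-2u^3$, $u_->u_+>0$, and $u_0^2-u_0'-u_+^2$ is subcritical.*

**Theorem B (large-data stability).** *Let $0<c\le f''(u)\le C(1+u^2)$ and $u_-<u_+$. For every step $u_0$ the solution is global, and $\sup_{t\ge1}\|u-u^R\|_{H^1}<\infty$. For every compact $K\subset(f'(u_-),f'(u_+))$,*
$$\|u(t)-u^R(t)\|_{L^2(tK)}+\|u(t)-u^R(t)\|_{L^\infty(tK)}\to0 .$$

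To my knowledge, Theorem A(a,b) gives the first Painlevé asymptotics for non-integrable equations (1.1) with $f''(u_+)\ne0$. Theorem B appears to be the first stability theorem for their rarefaction waves without viscosity. We do not treat the trailing edge, or the leading edge when solitons are emitted. We do not optimize $\gamma$.

For mKdV, (P) concerns the region $\mathcal T_{\rm II}$ of [4]. Our profile is the term $u(s)+s/2$ of [4, Theorem 1.1(II)], with $s=-2^{-1/3}y$ and Painlevé XXXIV parameter $b=1/4$. The further term $2^{1/3}a(s)q(-2^{1/3}s)$ printed there does not appear in our formula.

**Method.** The key is the exact monotonicity formula (3.3), which needs no smallness. It was suggested by the use of the diagonal Green's function by Killip and Vişan [12], and of Kato smoothing through the Miura map by Buckmaster and Koch [13]. We combine it with relative entropy in the sense of Dafermos and DiPerna, and with weighted $L^2$ estimates in the style of Kato [14] and Martel and Merle [15].

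## 2. Preliminaries and proof of Theorem B

### 2.1 Normalization

The function $V(x,t)=-\frac{f''(u_+)}6\big(u(x+f'(u_+)t,t)-u_+\big)$ is a step from some $a>0$ to $0$. It solves
$$V_t+V_{xxx}=F(V)_x,\qquad F(V)=3V^2+g(V),\quad g(V)=O(V^3),\tag{2.1}$$
with $F''(V)=6f''(u)/f''(u_+)$. Put
$$A=F'(a)/6,\quad h=(F'/6)^{-1},\quad \ell=(3t)^{1/3},\quad y=x/\ell,\quad\tau=\log\ell .$$
The fan is $r=h(\min(x_-/6t,A))$, and (P) reads $\ell^2V=U(y)+O_L(t^{-\gamma})$. Property (P) is invariant under translations of $x$ and $t$, and under $V\mapsto\lambda^2V(\lambda x,\lambda^3t)$. So we may start the clock at any time.

Until Section 6 we assume
$$\Lambda^{-1}\le F''(s)\le\Lambda(1+s^2),\qquad \Lambda^{-1}\le a\le\Lambda,\qquad\|F\|_{C^5[0,a]}\le\Lambda .\tag{2.2}$$
Constants may depend on $\Lambda$.

The standard energy method [14] gives a unique local smooth solution, which is a step at each time. It continues while $V$ and $V_x$ stay bounded. Admissibility persists forward in time, and then all derivatives decay rapidly at $+\infty$. A bound on $\|V\|_\infty+\|V_x\|_2$ suffices for continuation. This follows from Gronwall's inequality, the bound $\|V_x\|_6^3\le\|V_x\|_2^2\|V_{xx}\|_2$, and
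$$\frac d{dt}\int\Big(V_{xx}^2+\tfrac53F'V_x^2\Big)=\int\Big(\tfrac13F'''V_{xx}+\tfrac53F'F''\Big)V_x^3 .$$

### 2.2 The profile

We use the following facts from [16, 17]. The solution $q$ is smooth on $\mathbb R$, with $q>0$, $q'<0$, and $q\sim\mathrm{Ai}$ at $+\infty$. At $-\infty$ it has the termwise differentiable expansion $q\sim\sqrt{-y/2}\,(1+\frac1{8y^3}+\cdots)$.

Put $G=y+2U$. The equation for $q$ gives
$$G'+2qG=1 .\tag{2.3}$$
At $-\infty$ we have $G\sim(2|y|)^{-1/2}$, $G'\sim(2|y|)^{-3/2}$ and $G^{(j)}=O(|y|^{-1/2-j})$. At a zero of $G$ we would have $G'=1$, so $G>0$. At a zero of $G'$ we would have $G''=-2q'G>0$, so $G'>0$. Hence
$$0<G'<1,\qquad U>0,\qquad U'=\tfrac12(G'-1)<0,\qquad y+6U\ge|y|.\tag{2.4}$$

Define
$$S=\ell^{-2}U(y),\qquad\varpi=\ell^{-1}q(y),\qquad\Gamma=\ell G(y)=x+6tS .$$
Then $\varpi_t+\varpi_{xxx}=6\varpi^2\varpi_x$, $S=\varpi^2-\varpi_x$, and $S_t+S_{xxx}=6SS_x$.

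### 2.3 An approximate solution

Fix a smooth $\Theta$ with $0\le\Theta'\le1$, $\Theta(s)=0$ for $s\le-1$, and $\Theta(s)=s$ for $s\ge1$. Define the smoothed minimum
$$\mathfrak m_c(s,t)=c-\ell^{-2}\Theta(\ell^2(c-s)).$$
For $A\ell^2\ge2$ put
$$\Sigma=\mathfrak m_A(S,t),\qquad\bar V=h(\Sigma),\qquad\mathcal R=\bar V_t+\bar V_{xxx}-F(\bar V)_x .$$
Thus $F'(\bar V)=6\Sigma$. With $H=h\circ\mathfrak m_A$,
$$\mathcal R=H_t+6(S-\Sigma)H_sS_x+3H_{ss}S_xS_{xx}+H_{sss}S_x^3 .$$

The corner $\{|S-A|\le\ell^{-2}\}$ has length $O(\ell)$. On it $H_t=O(\ell^{-5})$, and for $j\ge1$ we have $\partial_s^jH=O(\ell^{2j-2})$ and $\partial_x^jS=O(\ell^{-2-j})$. To its left $\mathcal R=0$. To its right $\Sigma=S$ and
$$\ell^5\mathcal R=3h''\ell^{-2}U'U''+h'''\ell^{-4}U'^3=O(\ell^{-2})\quad\text{in }L^2(\langle y_+\rangle^4dy).\tag{2.5}$$
It follows that
$$-C\ell^{-3}\le\bar V_x\le0,\qquad|\bar V_{xxx}|+|\mathcal R|\le C\ell^{-5},\qquad\|\mathcal R\|_{H^1}\le Ct^{-3/2}.\tag{2.6}$$
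Since $U-y_-/2=G/2$ for $y<0$, we also have $\|\bar V-r\|_{H^1}\to0$. On compact subsets of $-6A<x/t<0$ we have $|\bar V_x|\ge c/t$ for large $t$.

### 2.4 Weighted estimates

Put $v=V-\bar V$ and
$$N(\bar V,v)=F(\bar V+v)-F(\bar V)-F'(\bar V)v,\qquad N_1=\int_0^vN(\bar V,s)\,ds .$$
Convexity gives $N\ge v^2/2\Lambda$ and $|N_1-vN|\le|v|N$. We have
$$v_t+v_{xxx}=(6\Sigma v+N)_x-\mathcal R,\qquad (N_1)_x=Nv_x+\bar V_x\big(N-\tfrac12F''(\bar V)v^2\big).$$
Integration by parts then gives, for any weight $\phi(x,t)$,
$$\begin{aligned}\frac d{dt}\int\phi v^2={}&\int(\phi_t+\phi_{xxx}-6\Sigma\phi_x)v^2+2\int\phi\bar V_xN-3\int\phi_xv_x^2\\&+2\int\phi_x(N_1-vN)-2\int\phi\mathcal Rv .\end{aligned}\tag{2.7}$$

**Lemma 1.** *For a unit interval $I$, a $C^1$ weight $\theta\ge0$, and $\varepsilon>0$,*
$$\int_I\theta|p|^3\le\varepsilon\int_I\theta p'^2+C_\varepsilon\big(1+\|p\|_{L^2(I)}^{4/3}\big)\int_I(\theta+|\theta'|)p^2 .$$

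*Proof.* Let $B=\int_I(\theta+|\theta'|)p^2$ and $D=\int_I\theta p'^2$. Then $\sup_I\theta p^2\le B+2\sqrt{BD}$. So the left side is at most $\|p\|_{L^2(I)}B^{1/2}(B+2\sqrt{BD})^{1/2}$. Apply Young's inequality. ∎

**Lemma 2.** *A solution starting from a step at time $T$, where $A\ell^2\ge2$, is global, and*
$$\sup_{t\ge T}\|v\|_2^2+\int_T^\infty\!\!\int|\bar V_x|N\le C\big(\|v(T)\|_2^2+T^{-1}\big),\qquad\sup_{t\ge T}\|v_x\|_2\le C'\big(1+\|v_x(T)\|_2\big).$$
*Here $C'$ depends only on $\Lambda$ and a bound for $\|v(T)\|_2$.*

*Proof.* The first bound follows from (2.6) and (2.7) with $\phi=1$. For the second, let $\mathcal H=\int(\frac12v_x^2+3\Sigma v^2+N_1)$. Then
$$\frac{d\mathcal H}{dt}=\int\bar V_tN-\int\mathcal R_xv_x-\int\mathcal R\,(6\Sigma v+N).$$
By (2.6), $|\bar V_t|\le C|\bar V_x|+Ct^{-5/3}$. By (2.2) and $\|v\|_\infty^2\le\|v\|_2\|v_x\|_2$,
$$\|N\|_1+\|N\|_2\le C'(1+\|v_x\|_2),\qquad \|N_1\|_1\le C'(1+\|v_x\|_2^{3/2}).$$
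Integrate in time and use the first bound. The supremum $s$ of $\|v_x\|_2$ over any compact interval of existence starting at $T$ satisfies $s^2\le C'(1+\|v_x(T)\|_2^2+s^{3/2})$. ∎

**Proof of Theorem B.** Global existence and the $H^1$ bound follow from Lemma 2. Let $0\le\theta\in C_c^\infty(-6A,0)$ and $I(t)=\int\theta(x/t)v^2$. Lemma 2 gives $\int^\infty I\,dt/t<\infty$. Formula (2.7) and the $H^1$ bound give $|I'|\le C/t$. So $I$ is integrable and Lipschitz as a function of $\log t$, and therefore $I\to0$. Interpolation with the $H^1$ bound gives uniform convergence. ∎

## 3. The entropy identity

The solution $\psi$ satisfies $\psi(x)=1+\int_x^\infty(x'-x)V\psi\,dx'$. Volterra iteration shows that $\psi$ and $\langle x_+\rangle^{3/2}\psi'$ depend continuously, in $L^\infty(x_0,\infty)$, on $V\in X(x_0,\infty)$.

Suppose $\psi>0$ on $[x_0,\infty)$, and put
$$w=-\psi'/\psi,\qquad\text{so that}\quad V=w^2-w_x .$$
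Positivity of $\psi$ on $[x_0,\infty)$ is an open condition. The function $w$ depends continuously on $V$ in the norm $\|w\|_*=\|\langle x_+\rangle^{1/2}w\|_2$ on this half-line.

**Lemma 3.** *Let $a=1$. Nonnegative potentials are subcritical. The subcritical potentials form an open subset of $1_{x<0}+X$, on which $\|w-1_{x<0}\|_*$ is locally bounded.*

*Proof.* Wherever $w\ge0$, the Riccati equation gives
$$-\big((w-1)^2\big)'\le-(w-1)^2+(V-1)^2 .$$
If $V\ge0$, then $\psi\ge1$ and $w\ge0$, so $w\to1$ at $-\infty$. If $V$ is subcritical, choose $x_0$ with $(w(x_0)-1)^2+\int_{-\infty}^{x_0}(V-1)^2<1$. This condition is open. Integrating to the left, it gives $|w-1|<1$ on $(-\infty,x_0]$, $\int_{-\infty}^{x_0}(w-1)^2\le1$, and $w\to1$. ∎

Let $V$ be an admissible solution of (2.1). Miura's identity shows that $e=w_t+w_{xxx}-6w^2w_x$ satisfies $(2w-\partial_x)e=g(V)_x$. Since $e$ decays at $+\infty$,
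$$e(x)=\int_x^\infty\exp\Big(-2\int_x^{x'}w\Big)\,g(V)_x(x')\,dx' .\tag{3.1}$$

**Lemma 4.** *Let $\bar w$ be a smooth function with mKdV residual $\bar e$, and let $\phi$ be a weight. Put $z=w-\bar w$, $W=\bar w^2-\bar w_x$ and $m=\phi_x+2\bar w\phi$. If boundary terms vanish, then*
$$\begin{aligned}\frac d{dt}\int\phi z^2={}&-3\int\phi_x(V-W)^2+\int\big(\phi_t-2W\phi_x+2W_x\phi+m_{xx}+4\bar wm_x\big)z^2\\&+2\int m_xz^3+2\int\phi z(e-\bar e).\end{aligned}\tag{3.2}$$

*Proof.* We have $z_t+z_{xxx}=(6\bar w^2z+6\bar wz^2+2z^3)_x+e-\bar e$. Apart from the forcing term, the left side of (3.2) therefore equals
$$-3\int\phi_x(z_x^2+z^4)+\int(\phi_t+\phi_{xxx}+12\bar w\bar w_x\phi-6\bar w^2\phi_x)z^2+\int(4\bar w_x\phi-8\bar w\phi_x)z^3 .$$
Since $V-W=z^2+2\bar wz-z_x$, the first term on the right of (3.2) equals
$$-3\int\phi_x(z_x^2+z^4)-\int\big(12\bar w^2\phi_x+6(\bar w\phi_x)_x\big)z^2-\int(12\bar w\phi_x+2\phi_{xx})z^3 .$$
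Subtract the two expressions and expand $m_x$ and $m_{xx}$. ∎

Take $\bar w=\varpi$ and $\phi=\Gamma$. Then $m=1$ by (2.3), and
$$\Gamma_t-2S\Gamma_x+2S_x\Gamma=\ell^{-2}\big(G(1+2U')-G'(y+2U)\big)=0.$$
So for KdV, when $w-\varpi$ decays,
$$\frac d{dt}\int\Gamma\,(w-\varpi)^2dx=-3\int G'(y)\,(V-S)^2dx\le0 .\tag{3.3}$$
Sections 4 and 5 use two modifications of this formula.

## 4. A criterion for Painlevé asymptotics

Regard the following as functions of $(y,\tau)$:
$$p=\ell^2v,\qquad P=\ell^2V-U,\qquad\zeta=\ell w-q .$$
Fix a smooth nondecreasing $\chi_0$ that equals $0$ on $(-\infty,-3]$ and $1$ on $[-2,\infty)$. For $Y\ge2$ and $\delta=A/50$, put
$$\chi=\chi_0(y/Y),\quad\beta=\chi_0(x/\delta t),\quad d=\sqrt{Y^2+y^2},\quad\omega_K=\Big(\frac{y+d}Y\Big)^K,$$
$$E=\int\chi G\zeta^2dy,\qquad J_K=\int\beta\,\omega_K\,p^2dy,\qquad\mathcal Z_t=[-4\delta t,-\delta t].$$
Note that $\omega_K'=K\omega_K/d$, and that $\omega_K\asymp(Y/d)^K$ for $y\le0$.

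**Proposition 5.** *For each $M\ge1$ there is $Y_0$, and for each $Y\ge Y_0$ there are $\mu>0$ and $T_0$, with the following property. Let $V$ be an admissible solution on $[T,\infty)$, with $T\ge T_0$. Assume:*

- *(H1) At $t=T$ we have $\psi>0$ on $y\ge-3Y$, $\|v\|_2\le M$, and $E+Y^{-1/4}(J_4+J_{3/2})\le M$.*
- *(H2) $|N-\frac12F''(\bar V)v^2|\le\mu v^2$ for all $x$ and all $t\ge T$.*
- *(H3) $\int_T^\infty\int_{\mathcal Z_t}v^2\,dx\,dt/t\le\mu$.*

*Then (P) holds. The constants depend on $F$ and $a$ only through $\Lambda$.*

*Proof.* Constants $C_M$ depend on $M$ but not on $Y$. Constants $C_Y$ depend on both. We choose $Y$ large, then $\mu$ small and $T_0$ large. In particular $\beta=1$ on $y\ge-3Y$, and $\Sigma=S$ on $x\ge-4\delta t$.

We work on the maximal time interval on which $\psi>0$ for $y\ge-3Y$ and
$$E+Y^{-1/4}(J_4+J_{3/2})\le400M .\tag{4.1}$$

**Step 1: bounds on $\zeta$.** On $y\ge-3Y$ we have $|P-p|=\ell^2|h(S)-S|\le C\ell^{-2}U^2$. Hence
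$$\hat J:=\int_{-3Y}^\infty\omega_4P^2\le2J_4+C_Y\ell^{-4}\le C_MY^{1/4}.$$
The Riccati equation reads $\zeta'=(2q+\zeta)\zeta-P$. The bound on $E$ gives a point $y_0\in[-2Y,-Y]$ with $\zeta(y_0)^2\le C_MY^{-1/2}$. While $|\zeta|\le q$ we have $-(\zeta^2)'\le P^2/2q$. Integrating to the left gives
$$\zeta^2\le C_MY^{-1/4}\le1\quad\text{on }[-3Y,y_0].$$

Consequently $|\zeta|\le\frac1{4G}+\chi G\zeta^2$ on $[-3Y,\infty)$. By (2.3), $1/G=2q+G'/G$. So the formula $\zeta(y)=\int_y^\infty\exp\big(-\int_y^{y'}(2q+\zeta)\big)P(y')\,dy'$ yields
$$|\zeta(y)|\le e^{E}\int_y^\infty\Big(\frac{G(y')}{G(y)}\Big)^{1/4}\exp\Big(-\frac32\int_y^{y'}q\Big)|P(y')|\,dy' .\tag{4.2}$$
By Cauchy–Schwarz,
$$|\zeta|\le C_Y\langle y\rangle^{-3/2}\hat J^{1/2},\qquad E\le C_Y\hat J.\tag{4.3}$$
In particular $\psi=\exp\int_y^\infty(q+\zeta)\ge1/C_Y$, so positivity of $\psi$ is not lost while (4.1) holds.

Now let $y\in[-3Y,-2Y]$. The kernel in (4.2) is at most $C_Me^{-c\sqrt Y(y'-y)}$ for $y'\le-Y$. It is at most $C_Me^{-cY^{3/2}}\langle y'\rangle^{1/4}$ for $y'\ge-Y$. Young's convolution inequality gives
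$$\int_{-3Y}^{-2Y}\zeta^2\le C_MY^{-1}\hat J .\tag{4.4}$$

**Step 2: the entropy.** Apply Lemma 4 with $\bar w=\varpi$ and $\phi=\chi\Gamma$. Now $m=\chi+\chi'G$, and
$$\frac{dE}{d\tau}=-3\int(\chi G)'P^2+\int(-\chi'G^2+m''+4qm')\zeta^2+2\int m'\zeta^3+2\int\chi G\zeta\,\ell^4e .$$
The functions $m'$ and $m''$ are $O(1/Y)$ and are supported in $[-3Y,-2Y]$. By (4.4), the second and third integrals are bounded above by $C_MY^{-3/2}\hat J$.

Put $k=\ell^4g(V)$. Expand $g$ about $\bar V$ and use (H2). On $y\ge-3Y$ this gives
$$|k|\le\mu p^2+C\ell^{-2}U(U+|p|)^2 .$$
By (4.3), the norms $\|q+\zeta\|_{L^1\cap L^\infty}$ and $\|G\zeta\|_\infty$ on $y\ge-3Y$ are at most $C_Y$. Integrating by parts in (3.1) gives $|\ell^4e|\le|k|+C_Y\int_y^\infty|k|$. So the last integral is at most $C_Y\int_{-3Y}^\infty\langle y\rangle|k|\le C_Y(\mu J_4+\ell^{-2})$. Altogether,
$$\frac{dE}{d\tau}\le-3\int\chi G'p^2+(C_MY^{-3/2}+C_Y\mu)J_4+C_Y\ell^{-2}.\tag{4.5}$$

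**Step 3: the weighted norms.** Let $K\in\{\frac32,4\}$ and $\omega=\beta\omega_K$. Apply (2.7) with $\phi=\ell^3\omega$. Use $F''(\bar V)\bar V_x=6S_x$, the identity $3+6U'=3G'$, (H2) and (2.5). This gives
$$\begin{aligned}\frac{dJ_K}{d\tau}\le{}&\int\big[\omega_\tau+\omega_{yyy}+(3G'+C\mu)\omega-(y+6U)\omega_y\big]p^2\\&-3\int\omega_yp_y^2+C\int\omega_y|p|^3+C_Y\ell^{-2}.\end{aligned}$$
We treat the cubic term with Lemma 1, taking $\theta=\omega_y\ge0$. Every unit $y$-interval $I$ that meets the support of $\beta$ is of one of two kinds.

- If $\beta=1$ on $I$, then (4.1) gives $\|p\|^2_{L^2(I)}\le C_MY^{1/4}(d/Y)^{3/2}$. Also $\omega_y+|\omega_{yy}|\le C\omega/d$. The error is at most $C_MY^{-5/6}\int_I\omega p^2$.
- Otherwise $\ell I\subset\mathcal Z_t$. Lemma 2 gives $\|p\|_{L^2(I)}^{4/3}\le C_M\ell^2$, and $\omega_y+|\omega_{yy}|\le C\ell^{-2}\omega_K$. The error is at most $C_M\int_I\omega_Kp^2$.

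The quadratic terms containing derivatives of $\beta$ obey the second bound too. On $\mathcal Z_t$ we have $\omega_K\le C_Y\ell^{-2K}$. Using (2.4), we obtain
$$\begin{aligned}\frac{dJ_K}{d\tau}\le{}&\int\beta\omega_K\Big[3G'-\frac{K|y|}d+C_MY^{-5/6}+C\mu\Big]p^2\\&+C_Y\Big(\ell^{-2}+\ell^{3-2K}\int_{\mathcal Z_t}v^2dx\Big).\end{aligned}\tag{4.6}$$

**Step 4: closing the estimates.** Put
$$\sigma=G'+|y|/d,\qquad D=\int\beta\omega_4\sigma p^2,\qquad\mathcal L=E+Y^{-1/4}J_4 .$$
Since $G'\ge c\langle y\rangle^{-3/2}$, we have $cY^{-3/5}\le\sigma\le2$. For large $Y$,
$$3\chi G'+Y^{-1/4}\beta\omega_4\big(4|y|/d-3G'\big)\ge\tfrac14Y^{-1/4}\beta\omega_4\sigma .$$
For $|y|\ge2Y$ this holds because $4|y|/d-3G'\ge8/\sqrt5-3>\frac12$. For $|y|\le2Y$ it holds because $\chi=1$ and $Y^{-1/4}\omega_4\le\frac12$.

Add (4.5) to $Y^{-1/4}$ times (4.6) with $K=4$. The errors proportional to $J_4$ total at most
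$$Y^{-1/4}\big(C_MY^{-5/4}+C_MY^{-5/6}+C_Y\mu\big)J_4 .$$
They are absorbed because $D\ge cY^{-3/5}J_4$. Thus
$$\frac{d\mathcal L}{d\tau}\le-\tfrac18Y^{-1/4}D+C_Y\ell^{-2}.\tag{4.7}$$

For $K=\frac32$, the bracket in (4.6) is negative on $y\le-Y$. On $y\ge-Y$ it is at most $4\sigma$, and $\omega_{3/2}\le10\,\omega_4$ there. So
$$\frac{dJ_{3/2}}{d\tau}\le40D+C_Y\Big(\ell^{-2}+\int_{\mathcal Z_t}v^2dx\Big).$$
Integrate these two inequalities and use (H3). The left side of (4.1) is then at most $321M+C_Y(\mu+T^{-2/3})<400M$. Hence (4.1) holds for all $t\ge T$.

By (4.3), $\mathcal L\le C_Y(D+\ell^{-4})$. So (4.7) makes $\mathcal L$ decay exponentially in $\tau$. Therefore there is $\gamma>0$ such that, for every $L$,
$$\int_{-L}^\infty\langle y\rangle^4P^2dy\le C_L\,t^{-4\gamma}.\tag{4.8}$$

**Step 5: uniform convergence.** Constants may now depend on $V$. For large $\lambda$ and $t\in[\frac12,1]$, put $Z=\lambda^2V(\lambda x,\lambda^3t)$. Then $Z_t+Z_{xxx}=F_\lambda(Z)_x$, and $|F_\lambda(Z)|\le CZ^2$ because $V$ is bounded. By (4.8), $\int_{-L}^\infty\langle x\rangle^4Z^2\le C_L$ for every $L$.

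For nondecreasing $\theta$,
$$\frac d{dt}\int\theta Z^2\le-3\int\theta'Z_x^2+\int\theta'''Z^2+C\int\theta'|Z|^3 .$$
Take $\theta=0$ for $x\le-L-2$ and $\theta'=1$ for $x\ge-L-1$. Lemma 1 gives $\int_{1/2}^1\int_{-L-1}^\infty Z_x^2\le C_L$.

Next take $\theta$ nondecreasing, equal to $0$ for $x\le-L-1$ and to $1$ for $x\ge-L$. With $\mathbf F=\int_0^ZF_\lambda$,
$$\begin{aligned}\frac d{dt}\int\theta\big(\tfrac12Z_x^2+\mathbf F\big)&=\int\theta'\Big[Z_{xx}(F_\lambda-Z_{xx})-\tfrac12(F_\lambda-Z_{xx})^2\Big]+\int\theta''Z_xF_\lambda+\tfrac12\int\theta'''Z_x^2\\&\le C\int_{-L-1}^{-L}(Z^4+Z_x^2)\le C_L\Big(1+\int_{-L-1}^\infty Z_x^2\Big).\end{aligned}$$
Integrate up to $t=1$ from a time at which $\int_{-L-1}^\infty Z_x^2\le C_L$, and control $\int\theta\mathbf F$ by Lemma 1. This gives $\int_{-L}^\infty Z_x(x,1)^2dx\le C_L$, uniformly in $\lambda$. So $\|P_y\|_{L^2(-L,\infty)}\le C_L$. Interpolation with (4.8) gives $\|P\|_{L^\infty(-L,\infty)}\le C_Lt^{-\gamma}$. ∎

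## 5. Reaching the criterion

In this section $a=1$, and we view (2.1) as KdV with forcing $g(V)_x$. For $t\ge1$ define
$$\bar w=\mathfrak m_1(\varpi,t),\qquad\phi=\frac{1-G'(y)}{2\bar w},$$
$$\mathcal E=\int\phi\,(w-\bar w)^2dx,\qquad\mathcal D=\int_{x\ge-5.9t}G'P^2dy .$$
Outside the half-line $\Omega=\{\varpi\ge1-\ell^{-2}\}$ we have $\bar w=\varpi$ and, by (2.3), $\phi=\Gamma$. On bounded time intervals $\phi\asymp\langle x_+\rangle$.

**Proposition 6.** *For each $B$ there is $C_*$, and for each $B$ and $T_1$ there is $\nu>0$, with the following property. Let $V$ be an admissible solution on $[1,T_1]$ with $\|g(V)_x\|_X\le\nu$. Suppose $V(1)$ is subcritical and*
$$\|V(1)-1_{x<0}\|_X+\|w(1)-1_{x<0}\|_*\le B .$$
*Then for $1\le t\le T_1$ the potential $V(t)$ is subcritical, and*
$$\mathcal E(t)+\int_0^\infty y^4P^2dy+\int_1^{T_1}\mathcal D(s)\frac{ds}s\le C_* .\tag{5.1}$$

*Proof.* Constants $C$ may depend on $B$, but not on $T_1$.

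Let $\Sigma_1=\mathfrak m_1(S,t)$. The $L^2$ estimate of Lemma 2 for KdV, with the forcing added to $\mathcal R$, gives $\|V-\Sigma_1\|_2\le C$ if $\nu T_1\le1$. The functions $\Sigma_1$ and $W=\bar w^2-\bar w_x$ differ by $O(\ell^{-2})$ on an interval of length $O(\ell)$, and agree elsewhere. So $\|V-W\|_2\le C$.

Work on the maximal interval on which $V$ is subcritical. Testing $V=w^2-w_x$ against $\theta^2$, for a unit-scale bump $\theta$, gives $\int\theta^2w^2\le2\int\theta^2|V|+4\int\theta'^2$. So $w^2$ and $w_x$ are bounded in $L^1$ on unit intervals, and $\|w\|_\infty\le C$.

As long as $\mathcal E\le C_1$, we have $\|w-1_{x<0}\|_*\le C(C_1,T_1)$. As in Step 1 above, this gives
$$\exp\Big(-2\int_x^{x'}w\Big)\le C(C_1,T_1)\,e^{-|[x,x']\cap\mathbb R_-|}\big(\langle x'_+\rangle/\langle x_+\rangle\big)^{1/4}.$$
Then (3.1) gives $\|e\|_*\le C(C_1,T_1)\nu$. The same kernel bound, applied to difference quotients of the Riccati equation, justifies differentiating $\mathcal E$ in time.

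Apply Lemma 4. Outside $\Omega$, the residual $\bar e$ and the coefficients of $z^2$ and $z^3$ vanish.

On $\Omega$ we have $\bar w\asymp1$ and $\langle y\rangle\ge c\ell^2$. So the $x$- and $t$-derivatives of $G'(y)$ are $O(\ell^{-6})$. As in §2.3, $\bar w_x\le0$ and $\partial_x^j\bar w=O(\ell^{-2-j})$ for $j\ge1$. Also $\bar e=O(\ell^{-5})$, with support of length $O(\ell)$. Therefore, on $\Omega$,
$$\phi_x\ge-C\ell^{-6},\qquad m=\phi_x+1-G',\qquad|m_x|+|m_{xx}|\le C\ell^{-4},$$
$$\phi_t-2W\phi_x+2W_x\phi=-\frac{1-G'}{2\bar w^2}\big(\bar w_t-6\bar w^2\bar w_x\big)+O(\ell^{-4})=O(\ell^{-4}).$$
It follows that
$$\frac{d\mathcal E}{dt}+3\int_{\mathbb R\setminus\Omega}G'(V-S)^2dx\le Ct^{-4/3}(1+\mathcal E)+C(C_1,T_1)\nu .$$
Choose $C_1=C_1(B)$ large and then $\nu$ small. Gronwall's inequality and continuity give $\mathcal E\le C_1$. They also bound $\int\mathcal D\,ds/s$, since $\Omega$ lies to the left of $-5.9t$ for $t$ larger than an absolute constant.

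Subcriticality is open by Lemma 3. At the end of the maximal interval, $\psi$ is a nonnegative nontrivial solution of $\psi''=V\psi$, hence positive. Fatou's lemma gives $w-1\in L^2(\mathbb R_-)$ there, and the Riccati equation then gives $w\to1$. So $V$ is subcritical on all of $[1,T_1]$.

It remains to bound $\mathcal I=\int_0^\infty y^4\tilde V^2dy$, where $\tilde V=\ell^2V$. For small $\nu$,
$$\frac{d\mathcal I}{d\tau}\le-\mathcal I+\mathcal I^{1/2}+\int_0^\infty\big(24y\tilde V^2-12y^3\tilde V_y^2-16y^3\tilde V^3\big)dy .$$
Put $\rho=y_+^{3/2}\tilde V$ and $\tilde w=\ell w$. The bound on $\mathcal E$ gives $\int_0^\infty\tilde w^2dy\le C$. Since $\tilde V=\tilde w^2-\tilde w_y$,
$$-16\int\tilde V\rho^2\le32\int|\tilde w\rho\rho_y|\le C\|\rho\|_2^{1/2}\|\rho_y\|_2^{3/2}\le\|\rho_y\|_2^2+C\|\rho\|_2^2 .$$
Also $\rho_y^2\le2y_+^3\tilde V_y^2+5y_+\tilde V^2$. Hence
$$\frac{d\mathcal I}{d\tau}\le-\frac12\mathcal I+C+C\int_0^\infty\tilde V^2dy\le-\frac12\mathcal I+C+C\mathcal D,$$
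and so $\mathcal I\le C$. ∎

We record three consequences. Fix $Y$, and let $T\le T_1$ be large depending on $Y$. Then at time $T$,
$$\begin{gathered}E\le C_*,\qquad\int\beta(\omega_4+\omega_{3/2})P^2dy\le CC_*+CY^{3/2}\mathcal D(T),\\ \int_{x\ge-5.9T}(V-S)^2dx\le C\,\mathcal D(T),\end{gathered}\tag{5.2}$$
with $C$ independent of $Y$ and $T$.

## 6. Proof of Theorem A

### 6.1 Part (b)

Modify $F$ outside a neighbourhood of $[0,a]$ so that (2.2) holds. Start the clock at $t=T$.

First evaluate (H1) at $V(T)=r(\cdot,T)$. On the support of $\beta$ we have $|p|\le C|U-y_-/2|$. So $J_4+J_{3/2}\le C\log Y$.

As $T\to\infty$, $\ell^2r\to y_-/2$ uniformly on $y\ge-3Y$, and both functions vanish for $y\ge0$. For the potential $y_-/2$, the function $\psi$ equals $1$ on $y\ge0$. On $y<0$ it is a positive growing combination of Airy functions. Its Miura variable is therefore $w_*=\sqrt{|y|/2}+O(1/|y|)$ at $-\infty$. Thus
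$$\limsup_{T\to\infty}E\le\int G(w_*-q)^2dy<\infty .$$

So (H1) holds with strict inequalities for large $T$, with $M$ independent of $Y$. Fix $Y$ and $\mu$ from Proposition 5. By continuity, (H1) persists for data within distance $\eta$ in $X$.

By Lemma 2, $\|v_x\|_2$ stays bounded. Also $\sup_t\|v\|_2$ and the integral in (H3) tend to $0$ as $T\to\infty$ and $\eta\to0$. Hence $\sup_t\|v\|_\infty\to0$. This gives (H2), and shows that $V$ never leaves the region where $F$ is unmodified. Proposition 5 applies. ∎

### 6.2 Part (c)

For KdV, scale to $a=1$ and start at $t=1$. Proposition 6 applies for every $T_1$, so $\mathcal D(T_n)\to0$ along some sequence $T_n\to\infty$. Here $p=P$ on the support of $\beta$. By (5.2) and Lemma 2, (H1) holds at $T_n$ for large $n$, with $M$ independent of $Y$. Condition (H2) is trivial. Condition (H3) holds for large $n$ by Lemma 2. Proposition 5 gives (P).

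For mKdV, put $c=u_+$ and $\rho(x,t)=u(x-6c^2t,t)-c$. Then $V=2c\rho+\rho^2-\rho_x$ solves KdV with subcritical data. So $V$ is bounded and satisfies (P). The Riccati equation bounds $u$ and $u_x$, so $u$ is global. Moreover,
$$\rho(x)=\int_x^\infty e^{-2c(x'-x)}(V-\rho^2)\,dx' .$$
A continuity argument from $x=+\infty$ gives $\rho=O_L(\ell^{-2})$ on $y\ge-L$. Inserting this bound gives $\ell^2\rho=U(y)/2c+O_L(t^{-\gamma}+\ell^{-1})$. Since $f''(c)=-12c$, this is (P). ∎

### 6.3 Part (a)

The normalized datum is $\epsilon^2\varphi$, with $\epsilon>0$ small. Modify $F$ away from $0$ so that $3\le F''\le9$ and $F'''$ is bounded. After scaling and translation, the problem has flux and datum
$$F_\epsilon(V)=\epsilon^{-4}F(\epsilon^2V),\qquad V(x,1)=\varphi\big((x+3)/\epsilon\big).$$
Here $a=1$, $A\to1$ as $\epsilon\to0$, and (2.2) holds uniformly in $\epsilon$.

The new difficulty is (H3). In these units the radiation has mass of order one. Without integrability it might later form a soliton that crosses the fan. Steps 2 and 3 show that its mass is too small for this.

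**Step 1: the perturbation is small.** We have $V(1)\to1_{x<-3}$ in $X$. By Lemma 3, the initial hypotheses of Proposition 6 hold for small $\epsilon$, with an absolute constant $B$.

Lemma 2 gives $\|v\|_2\le C$, $\|v_x\|_2\le C\epsilon^{-1/2}$ and $\|V\|_\infty\le C\epsilon^{-1/4}$ for all $t\ge1$. So the modification of $F$ is never seen, and
$$F_\epsilon''=6+O(\epsilon^{7/4})\quad\text{on the ranges of $V$ and $\bar V$, for all }t\ge1.\tag{6.1}$$
This gives (H2) for small $\epsilon$.

Apply (2.7) with a smooth nondecreasing weight $\phi\asymp\langle x_+\rangle^4$. Lemma 1 and Gronwall's inequality give $\|v\|_X\le C(T_1)$ on $[1,T_1]$. Hence $\|\langle x_+\rangle V\|_\infty^2\le C(T_1)\epsilon^{-1/2}$, and
$$\|g(V)_x\|_X\le C\epsilon^2\|\langle x_+\rangle V\|_\infty^2\|V_x\|_2\le C(T_1)\,\epsilon\quad\text{on }[1,T_1].\tag{6.2}$$
So Proposition 6 applies on any fixed interval $[1,T_1]$ once $\epsilon$ is small.

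**Step 2: the radiated mass.** Let $\Theta_0$ vanish for $s\le-1$ and satisfy $\Theta_0''=(1-|s|)_+$. Then $\Theta_0(s)=s+\Theta_0(-s)$, and $\Theta_0=(1+s)^3/6$ on $[-1,0]$. For $t\ge1$ put
$$\hat V=\frac{t^{-2/3}}6\Big[\Theta_0\Big(\frac{-x}{t^{1/3}}\Big)-\Theta_0\Big(\frac{-x-6t}{t^{1/3}}\Big)\Big].$$
This is a nonincreasing smoothing of the KdV fan.

Its KdV residual $\hat{\mathcal R}$ vanishes except where $|s|\le1$, with $s=-x/t^{1/3}$ or $s=(x+6t)/t^{1/3}$. There
$$\hat{\mathcal R}=\tfrac16t^{-5/3}(\pm b_0-\Theta_0'''),\qquad b_0=\Theta_0(\Theta_0'-\tfrac23)-\tfrac13s\Theta_0' .$$
We claim $|b_0|\le\frac16$. For $-1\le s\le0$, the two terms of $b_0$ lie in $[-\frac19,0]$ and $[0,\frac16]$. For $0\le s\le1$,
$$b_0=\Theta_0(-s)\big(\tfrac13-\Theta_0'(-s)\big)-\tfrac13s(1-s)^2,$$
so $|b_0|\le\frac1{18}+\frac4{81}<\frac16$. Thus $\|\hat{\mathcal R}\|_2\le\frac7{18}t^{-3/2}$.

Since $\hat V_x\le0$, the $L^2$ identity gives
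$$\frac d{dt}\|V-\hat V\|_2\le\|\hat{\mathcal R}\|_2+\|g(V)_x\|_2 .$$
At $t=1$, the KdV fan has $L^2$ distance $1/\sqrt2$ from $1_{x<-3}$, and distance at most $1/18$ from $\hat V$. Hence, on $[1,T_1]$ and as $\epsilon\to0$,
$$\|V-\hat V\|_2^2\le\Big(\frac1{\sqrt2}+\frac1{18}+\frac79\Big)^2+o(1)\le2.374 .\tag{6.3}$$

**Step 3: a barrier.** Let $b=0.26$ and $R>1$. Since $\frac23b\cdot5.8>1$, there is a smooth $\Phi$ with
$$\Phi=1\text{ on }(-\infty,-5.9],\qquad\Phi=R\text{ on }[-0.1,\infty),\qquad0\le\Phi'\le b\,\Phi^{5/3}.$$
Indeed, let $\Phi^{-2/3}$ decrease from $1$ to $R^{-2/3}$ with slope at most $\frac23b$ in absolute value. Put $\mathcal Q(t)=\int\Phi(x/t)v^2dx$.

*Claim. Suppose $\epsilon$ is small, $T$ is large depending on $R$, and $\mathcal Q(T)\le2.38$. Then $\int_T^\infty\int_{\mathcal Z_t}v^2\,dx\,dt/t\le120/R$.*

To prove this, put
$$I=\int_{-5.9t}^{-\delta t}\Phi v^2dx,\qquad D=\int\Phi'v_x^2dx,\qquad\kappa=\Phi'/\Phi,$$
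with $\Phi$ and $\kappa$ evaluated at $x/t$. Use (2.7) with $\phi=\Phi(x/t)$. Then $\phi_t-6\Sigma\phi_x=-\Gamma\phi_x/t\le0$. Also $6tS_x=G'-1$. With (6.1), we obtain
$$t\mathcal Q'\le-(1-o(1))I-3D+(4+o(1))\,I\,\|\kappa v\|_\infty+C_Rt^{-1/2}.$$
Here $o(1)\to0$ as $\epsilon\to0$ and $T\to\infty$, uniformly in $t\ge T$.

Since $\kappa^2\le b^{3/2}\sqrt{\Phi\Phi'}$,
$$\|\kappa v\|_\infty^2\le\int|\kappa v\,(\kappa v)_x|\le b^{3/2}\sqrt{DI}+C_R/t .$$
Young's inequality $4D^{1/4}s^{3/4}\le3D+3^{2/3}s$ then gives
$$t\mathcal Q'\le-\big[1-o(1)-(1+o(1))\,b\,(3I)^{2/3}\big]I+C_Rt^{-1/2}.$$
While $\mathcal Q\le2.4$, we have $b(3I)^{2/3}\le0.26\cdot7.2^{2/3}<0.97$. So $t\mathcal Q'\le-0.02\,I+C_Rt^{-1/2}$. For large $T$, continuity gives $\mathcal Q<2.4$ for all $t\ge T$, and $\int_T^\infty I\,dt/t\le120$. Since $\Phi=R$ on $\mathcal Z_t$, the claim follows.

**Step 4: choice of parameters.** We choose the parameters in the following order.

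1. Fix $M$ large in terms of $C_*$ and the bound on $\|v\|_2$.
2. Take $Y$, $\mu$ and $T_0$ from Proposition 5, and set $R=120/\mu$.
3. Take $\eta>0$ small and $T_2\ge T_0$ large, depending on $Y$ and $R$.
4. Take $T_1$ with $\log(T_1/T_2)\ge C_*/\eta$.
5. Take $\epsilon$ small.

By (5.1), there is $T\in[T_2,T_1]$ with $\mathcal D(T)\le\eta$. On $[1,T_1]$ we have $\|\bar V-\Sigma_1\|_X\to0$ as $\epsilon\to0$. So (5.2) gives (H1) at time $T$.

Also $\|\hat V-\Sigma_1\|_2\to0$ as $t\to\infty$. So (6.3) and (5.2) give
$$\mathcal Q(T)\le\|v(T)\|_2^2+R\int_{x\ge-5.9T}v^2dx\le2.38 .$$
The claim in Step 3 now gives (H3), and (6.1) gives (H2). Proposition 5 yields (P). ∎
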